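\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Ham}{\mathrm{Ham}}
\newcommand{\Id}{\mathrm{id}}
\newcommand{\osc}{\mathrm{osc}}
\newcommand{\length}{\mathrm{length}}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathcal A}
\newcommand{\NN}{\mathcal N}

\begin{document}

\title{An Exact Classification of Bi-invariant Finsler Metrics
on Hamiltonian Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Bi-invariant Finsler metrics on the Hamiltonian group of a closed
connected symplectic manifold are known to be equivalent to Hofer's
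metric. We determine them up to equality. Each one is generated by
$N(\max H,-\min H)$ for a unique norm $N$ on the plane with the
symmetries of the square. In particular, after rescaling, it differs
from Hofer's metric by a factor of at most $2$, and this is optimal.
The same expression computes the length of smooth paths in every
bi-invariant metric, Finsler or not, in which such paths have finite
length. To establish the uniqueness of $N$, we prove the nonsqueezing
theorem for the fibrations associated with short Hamiltonian loops.
\end{abstract}

\section{Introduction and Main Results}

Hofer's metric is obtained by measuring Hamiltonian functions in the
uniform norm. Many other norms on functions are invariant under
Hamiltonian diffeomorphisms, and each of them defines a bi-invariant
geometry. The aim of this paper is to list all of these geometries. We
show that the passage from a norm to a distance erases everything about
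a Hamiltonian except for two numbers, its maximum and its minimum.

Throughout, $(M,\omega)$ is a closed connected symplectic manifold of
dimension $2n\geq 2$, and $\A$ is the space of smooth functions on $M$
of zero mean. A smooth family $H_t\in\A$, $t\in[0,1]$, generates a flow
$\phi_H^t$ through $i_{X_{H_t}}\omega=-dH_t$, and the maps
$\phi_H=\phi_H^1$ form the group $\Ham(M,\omega)$; see~\cite{HZ,P} for
background. A pseudo-norm $\|\cdot\|$ on $\A$ is \emph{invariant} if
$\|f\circ\phi\|=\|f\|$ for all $f\in\A$ and $\phi\in\Ham(M,\omega)$. It
\emph{generates} the pseudo-metric
\[
 d(\phi,\psi)=\inf\Bigl\{\int_0^1\|H_t\|\,dt\ \Big|\
 \phi_H=\psi\phi^{-1}\Bigr\},
\]
and the pseudo-metrics arising in this way are called
\emph{bi-invariant Finsler}. The norms $\|f\|_\infty$ and
$\max f-\min f$ generate the two usual versions $d_\infty$ and $d_\osc$
of Hofer's metric, which are non-degenerate by~\cite{H,LM1}.

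Eliashberg and Polterovich~\cite{EP} showed that the $L_p$-norms with
$p<\infty$ generate the zero pseudo-metric, and asked to what extent
Hofer's metric is unique. The answer known so far is the following.

\begin{theorem}[\cite{BO,BS1,OW}]\label{thm-known}
Let $\|\cdot\|$ be an invariant pseudo-norm on $\A$.
\begin{enumerate}
\item[(i)] There is a constant $C$ with
$\|\cdot\|\leq C\|\cdot\|_\infty$.
\item[(ii)] The generated pseudo-metric either vanishes or is
bi-Lipschitz equivalent to $d_\infty$.
\end{enumerate}
\end{theorem}

For $C^\infty$-continuous pseudo-norms, part (i) is the main theorem of
Buhovsky and Ostrover~\cite{BO}. Lempert~\cite{Le} found a second
proof, and Buhovsky and Stoki\'c~\cite{BS1} removed the continuity
assumption.\footnote{The result is stated in~\cite{BS1} for norms. For
a pseudo-norm, apply it to $\|\cdot\|+\|\cdot\|_\infty$.} Part (ii)
follows from (i) and a theorem of Ostrover and Wagner~\cite{OW}.
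Buhovsky and Stoki\'c~\cite{BS2} have since obtained a classification,
again up to equivalence, for open exact manifolds. They also proved one
identity of the kind that interests us here: on such a manifold,
$\|\cdot\|_\infty+\|\cdot\|_{L_1}$ generates precisely Hofer's metric
on the kernel of the Calabi homomorphism.

Theorem~\ref{thm-known} does not identify the metric, and its constants
depend on the norm. This leaves the following problem.

\medskip
\noindent{\bf Question:} What are the bi-invariant Finsler metrics on
$\Ham(M,\omega)$, and when do two norms generate the same one?
\medskip

Let $\NN$ be the set of pseudo-norms $N$ on $\R^2$ such that
$N(a,b)=N(b,a)=N(|a|,|b|)$. Such an $N$ is non-decreasing in each
variable on the positive quadrant, and it is a norm unless it is zero.
Hence
\[
 \|f\|_N:=N(\max f,-\min f)
\]
is an invariant pseudo-norm on $\A$. Denote by $d_N$ the pseudo-metric
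it generates. Our main result answers the question completely.

\begin{theorem}\label{thm-main}
Let $(M,\omega)$ be a closed connected symplectic manifold.
\begin{enumerate}
\item[(i)] The pseudo-metric generated by any invariant pseudo-norm
$\|\cdot\|$ on $\A$ is equal to $d_N$ for some $N\in\NN$.
\item[(ii)] One has $d_{N'}\leq d_N$ if and only if $N'\leq N$. Thus
$N\mapsto d_N$ is a bijection from $\NN$ onto the set of bi-invariant
Finsler pseudo-metrics on $\Ham(M,\omega)$.
\item[(iii)] The element $N$ in {\rm (i)} is given, for $a,b>0$, by
\[
 N(a,b)=\inf\bigl\{\|f\|\ \big|\ f\in\A,\ \max f=a,\ \min f=-b\bigr\}.
\]
\end{enumerate}
\end{theorem}

For example, $\|\cdot\|_\infty+c\|\cdot\|_{L_p}$ generates exactly
$d_\infty$ for all $c\geq0$ and $1\leq p<\infty$. On the other hand,
the $\ell_p$-norms on the plane give pairwise non-proportional metrics.
The theorem also replaces the constants in
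Theorem~\ref{thm-known}(ii) with a universal one.

\begin{corollary}\label{cor-two}
For every bi-invariant Finsler pseudo-metric $d$ there is $c\geq 0$
such that
\[
 \tfrac c2\, d_\infty\ \leq\ \tfrac c2\, d_\osc\ \leq\ d\ \leq\
 c\,d_\infty .
\]
The ratio $2$ between the outer terms is optimal on every $M$.
\end{corollary}

We deduce Theorem~\ref{thm-main}(i) from a statement in which no norm
is given in advance. For an arbitrary pseudo-metric $d$ and a path
$\alpha$, let $\length_d(\alpha)$ be the supremum of
$\sum_j d(\alpha(t_j),\alpha(t_{j+1}))$ over all partitions of $[0,1]$.
Call a bi-invariant pseudo-metric on $\Ham(M,\omega)$ \emph{admissible}
if all smooth paths have finite length. For Finsler lengths, this is
the standing assumption of~\cite{BO}. It also holds, for instance, for
the spectral metric, which is bounded by $d_\osc$.

\begin{theorem}\label{thm-length}
For every admissible $d$ there is a unique $N\in\NN$ such that every
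Hamiltonian flow satisfies
\[
 \length_d\{\phi_H^t\}=\int_0^1N(\max H_t,-\min H_t)\,dt .
\]
In particular, $d\leq d_N\leq N(1,1)\,d_\infty$.
\end{theorem}

\begin{remark}
Theorems~\ref{thm-main}(i) and~\ref{thm-length}, and the inequalities
in Corollary~\ref{cor-two}, are derived from
Theorem~\ref{thm-known}(i) by elementary arguments. Parts (ii) and
(iii) of Theorem~\ref{thm-main} also use Gromov--Witten theory for
general closed symplectic manifolds. They rest on a nonsqueezing
theorem for the fibrations defined by Hofer-short loops
(Theorem~\ref{thm-nonsqueezing}). McDuff~\cite{M2} proved such a
theorem for spherically rational manifolds, and a weighted version for
all manifolds. The unweighted statement, which is the one we need, was
left open in~\cite[Remark 4.15]{M2}.
\end{remark}

\noindent{\bf Structure of the paper:} Section~\ref{sec-outline}
describes the ideas. Section~\ref{sec-inf} treats one-parameter
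subgroups, and Section~\ref{sec-length} deduces
Theorem~\ref{thm-length}. Theorem~\ref{thm-main} and its corollary are
proved in Section~\ref{sec-main}. The Appendix contains a continuity
lemma.

\medskip
\noindent{\bf Notations:} We write $\mu$ for the probability measure
proportional to $\omega^n$, $\|\cdot\|_1$ for the norm of $L_1(\mu)$,
and $s_+=\max(s,0)$. We put
\[
 E^+(H)=\int_0^1\max H_t\,dt,\qquad E^-(H)=-\int_0^1\min H_t\,dt .
\]
A standard symplectic ball of radius $R$ has \emph{capacity} $\pi R^2$.
The usual estimate
$d_\infty(\phi_H,\phi_K)\leq\int_0^1\|H_t-K_t\|_\infty\,dt$ will be
used without comment.

\section{Outline of the Proof}\label{sec-outline}

An admissible $d$ assigns a speed $\|f\|_d$ to each one-parameter
subgroup $\phi_f^t$. The speed is an invariant pseudo-norm, and so
Theorem~\ref{thm-known}(i) implies that $d$ is Lipschitz with respect
to Hofer's metric. The main task is to show that $\|f\|_d\leq\|g\|_d$
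whenever the range of $f$ is contained in the range of $g$. This takes
the first two steps below.

\medskip
\noindent{\bf Concentrating a Hamiltonian:} We fill most of $M$ with
tiny cubes, make $f$ constant on each of them, and subtract bump
functions that nearly cancel these constants. The resulting function
$h$ is small in $L_1$, and its range is essentially contained in that
of $f$. The flow of the subtracted function is a product of two
commutators, each involving a Hofer-small permutation of the cubes.
Therefore the flows of $f$ and $h$ are Hofer-close. Hamiltonian
permutations of a grid are used in~\cite{BO}. Estimating a norm through
commutators goes back to~\cite{EP}, and our telescoping sum is a
variant of Sikorav's trick (see~\cite[Chapter 5]{HZ} and~\cite{BIP}).

\medskip
\noindent{\bf Comparing norms:} If $h$ is small in $L_1$ and its range
lies inside that of $g$, then the values of $h$ on a fine grid are
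close to an average of permutations of the values of $g$. By duality,
$\|h\|\leq\|g\|$ for every invariant pseudo-norm. This step follows the
circle of ideas of~\cite{OW,Le}.

\medskip
\noindent{\bf Distinguishing the metrics:} To recover $N$ from $d_N$
we need paths that minimize $E^+$ and $E^-$ separately among all short
paths with the same endpoints, homotopic or not. As in~\cite{LM2,M2},
this reduces to nonsqueezing in a fibration $P\to S^2$. We obtain it by
combining the associativity of the quantum product of $P$ with the
relation $u^{n+1}=0$ for the coupling class. That this relation
constrains the action of a loop is an idea from the work of
Schwarz~\cite{Sch} on aspherical manifolds. McDuff~\cite{M3} developed
it under assumptions on the quantum product or the Chern class of $M$.

\section{An Infinitesimal Version of the Main Result}\label{sec-inf}

In this section $d$ is admissible and $\nu(\phi)=d(\Id,\phi)$. For
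$f\in\A$ set
\[
 \|f\|_d=\sup_{t>0}\frac{\nu(\phi_f^t)}{t}.
\]

\begin{theorem}\label{thm-inf}
There is $N\in\NN$ such that $\|\cdot\|_d=\|\cdot\|_N$.
\end{theorem}

We derive the theorem from three propositions, which are proved in the
subsections that follow.

\begin{proposition}\label{prop-speed}
The function $\|\cdot\|_d$ is an invariant pseudo-norm on $\A$, and
$\|f\|_d=\lim_{t\to0^+}\nu(\phi_f^t)/t$. Moreover,
\begin{equation}\label{eq-upper}
 \nu(\phi_H)\leq\int_0^1\|H_t\|_d\,dt
\end{equation}
for every $H$, and $d\leq Cd_\infty$ for some constant $C$.
\end{proposition}

\begin{proposition}\label{prop-concentrate}
Let $f\in\A$ satisfy $-b<f<a$, and let $\delta>0$. There is a sequence
$h_k\in\A$ with $-b\leq h_k\leq a$ and $\|h_k\|_1<\delta$, such that
$d_\infty(\phi_{h_k}^t,\phi_f^t)\to0$ for every $t>0$.
\end{proposition}

\begin{proposition}\label{prop-compare}
Let $g\in\A$ and $a,b>0$ satisfy $\min g<-b$ and $a<\max g$. There is
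$\delta>0$ with the following property. If $h\in\A$,
$-b\leq h\leq a$ and $\|h\|_1<\delta$, then $\|h\|\leq\|g\|$ for every
invariant pseudo-norm on $\A$.
\end{proposition}

We also need a supply of test functions and a way to recognize the
elements of $\NN$. Fix two distinct points $x_+,x_-\in M$.

\begin{definition}
A \emph{peak function of type} $(a,b)\in(0,\infty)^2$ is a function
$f\in\A$ with $-b\leq f\leq a$, which equals $a$ near $x_+$ and $-b$
near $x_-$.
\end{definition}

Taking the difference of two bumps with equal integrals, one gets peak
functions of any type with arbitrarily small $L_1$-norm. A sum of peak
functions is a peak function, and the types add.

\begin{remark}\label{rmk-extension}
Suppose that $N:(0,\infty)^2\to[0,\infty)$ is positively homogeneous,
subadditive, symmetric and non-decreasing in each variable. Then
$N(a+\epsilon,b+\epsilon)\leq N(a,b)+\epsilon N(1,1)$, so $N$ is
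Lipschitz and extends to the closed quadrant. The formula $N(|a|,|b|)$
then gives its unique extension to an element of $\NN$.
\end{remark}

\begin{proof}[\bf Proof of Theorem~\ref{thm-inf}]
We claim that for $f,g\in\A$ with $g\neq0$,
\begin{equation}\label{eq-monotone}
 f(M)\subset g(M)\quad\Longrightarrow\quad\|f\|_d\leq\|g\|_d .
\end{equation}
Replacing $g$ by $cg$ and letting $c\downarrow1$, we may assume that
there are $a,b>0$ with $\min g<-b<f<a<\max g$. Take $\delta$ from
Proposition~\ref{prop-compare}, and then $h_k$ from
Proposition~\ref{prop-concentrate}. Since $d\leq Cd_\infty$, for every
$t>0$ we have
\[
 \nu(\phi_f^t)=\lim_k\nu(\phi_{h_k}^t)\leq t\,\sup_k\|h_k\|_d
 \leq t\,\|g\|_d .
\]
This proves~\eqref{eq-monotone}.

It follows that $\|f\|_d=N(\max f,-\min f)$ for all $f\neq0$, where $N$
is a function on $(0,\infty)^2$ that is non-decreasing in each
variable. Since $\|cf\|_d=|c|\,\|f\|_d$, it is homogeneous and
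symmetric. The triangle inequality for peak functions shows that it is
subadditive. Remark~\ref{rmk-extension} completes the proof.
\end{proof}

\subsection{Proof of Proposition~\ref{prop-speed}}

The next lemma is proved in the Appendix.

\begin{lemma}\label{lem-continuity}
Let $\alpha_k,\alpha$ be Hamiltonian flows, with $\alpha_k\to\alpha$ in
$C^\infty([0,1]\times M,M)$. Then $d(\alpha_k(1),\alpha(1))\to0$.
\end{lemma}

Let $\ell$ be the $d$-length of $\{\phi_f^t\}_{t\in[0,1]}$. For
$0<t\leq1$ we have $\lfloor1/t\rfloor\,\nu(\phi_f^t)\leq\ell$, and so
$\nu(\phi_f^t)\leq2\ell t$. By the triangle inequality the last bound
holds for all $t>0$. Thus $\|f\|_d$ is finite. Given $T,t>0$, write
$T=jt+s$ with $j\in\Z$ and $0\leq s<t$. Then
\[
 \nu(\phi_f^T)\leq T\,\frac{\nu(\phi_f^t)}{t}+2\ell t .
\]
Letting $t\to0$, we see that the supremum defining $\|f\|_d$ equals the
stated limit.

Homogeneity and invariance of $\|\cdot\|_d$ follow from the
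bi-invariance of $d$. For the remaining claims we use the Trotter and
Euler approximations
\[
 \bigl(\phi_f^{s/k}\phi_g^{s/k}\bigr)^k\longrightarrow\phi_{f+g}^s,
 \qquad
 \phi^{s/k}_{H_{(k-1)s/k}}\cdots\phi^{s/k}_{H_{s/k}}\,\phi^{s/k}_{H_0}
 \longrightarrow\phi_H^s ,
\]
where all the factors on the left are autonomous flows. These are
one-step schemes for smooth differential equations with a parameter
$s\in[0,1]$, so they converge with all derivatives in $(s,x)$. Apply
Lemma~\ref{lem-continuity} to the first one, with $tf$ and $tg$ in
place of $f$ and $g$. We get
$\nu(\phi_{f+g}^t)\leq t\|f\|_d+t\|g\|_d$, so $\|\cdot\|_d$ is a
pseudo-norm.

By Theorem~\ref{thm-known}(i), $\|\cdot\|_d\leq C\|\cdot\|_\infty$. In
particular $\|H_t\|_d$ is continuous in $t$. The second approximation
now gives
\[
 \nu(\phi_H)\leq\lim_k\frac1k\sum_{j=0}^{k-1}\|H_{j/k}\|_d
 =\int_0^1\|H_t\|_d\,dt\leq C\int_0^1\|H_t\|_\infty\,dt .
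\]
This yields both~\eqref{eq-upper} and $d\leq Cd_\infty$. \qed

\subsection{Grids and their permutations}\label{subsec-grids}

A \emph{frame} consists of finitely many pairwise disjoint Darboux
charts $W_\alpha\subset M$, each identified with an open coordinate
cube in $\R^{2n}$, and of closed coordinate cubes
$B_\alpha\subset W_\alpha$. All vertices are required to have dyadic
rational coordinates. We put $B=\bigcup_\alpha B_\alpha$.

The letter $r$ will denote a number of the form $2^{-j}$. When $r$ is
small, the grid $r\Z^{2n}$ divides every $W_\alpha$ and $B_\alpha$ into
open cubes of side $r$, which we call \emph{cells}. Given
$0<\theta<1/4$, choose a smooth function $\chi_0:\R\to[0,1]$ supported
in $[\theta,1-\theta]$, equal to $1$ on $[2\theta,1-2\theta]$, and
satisfying $\chi_0(1-s)=\chi_0(s)$. By translating and rescaling
$[\theta,1-\theta]^{2n}$ and $\prod_l\chi_0(x_l)$, we equip each cell
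$i$ with a closed cube $Q_i$ and a bump function $\chi_i$ supported in
$Q_i$. The centre of the cell is denoted by $z_i$. We number the cells
contained in $B$ by $1,\dots,L$.

A map $\psi\in\Ham(M,\omega)$ \emph{realizes} a permutation $\sigma$ of
a set of cells if $\psi(Q_i)=Q_{\sigma(i)}$ and
$\chi_i\circ\psi^{-1}=\chi_{\sigma(i)}$ for each cell $i$ in that set.
The following three lemmas are proved in
Subsection~\ref{subsec-technical}.

\begin{lemma}\label{lem-frame}
Let $\varrho$ be a finite positive Borel measure on $M$, and let
$\eta>0$. There is a frame with $\varrho(M\setminus B)<\eta$, in whose
charts all hyperplanes $\{x_l=c\}$ with $c$ dyadic are $\varrho$-null.
\end{lemma}

\begin{lemma}\label{lem-permute}
Given a frame, there is $r_0>0$ such that for all $r<r_0$ and all
$\theta$, every permutation of $\{1,\dots,L\}$ can be realized.
\end{lemma}

\begin{lemma}\label{lem-small}
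Given a frame and $\theta$, there is a constant $C$ such that for all
sufficiently small $r$, and all real $a_1,\dots,a_L$ with $\sum a_i=0$,
the function $v=\sum a_i\chi_i$ satisfies
$d_\infty(\Id,\phi_v)\leq Cr^2$.
\end{lemma}

The point of the last estimate is that it depends neither on the number
of cells nor on the size of the coefficients.

\subsection{Proof of Proposition~\ref{prop-concentrate}}

Fix $0<\eta<1/2$ with $4\eta\|f\|_\infty<\delta$. Choose a frame with
$\mu(M\setminus B)<\eta$, and $\theta$ with $(1-4\theta)^{2n}>1-\eta$.
For every small $r$, the set $Z=\bigcup_{i=1}^L\{\chi_i=1\}$ then
satisfies $\mu(M\setminus Z)<2\eta$.

Put $c_i=f(z_i)$ and $\bar c=\frac1L\sum c_i$. Let
$\widetilde\chi_i:M\to[0,1]$ be a smooth function supported in the
$i$-th cell and equal to $1$ near $Q_i$. Define
\[
 f_r=f+\sum_{i=1}^L\widetilde\chi_i\,(c_i-f),\qquad
 v_r=\sum_{i=1}^L(c_i-\bar c)\chi_i,\qquad
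 h_r=f_r-v_r-\int f_r\,d\mu .
\]
All the $\chi_i$ have the same integral, so $h_r\in\A$. As $r\to0$ we
have $\|f_r-f\|_\infty\to0$, and hence $\int f_r\,d\mu\to0$. We check
the three required properties.

On $Q_i$ we have $f_r-v_r=(1-\chi_i)c_i+\chi_i\bar c$, and outside
these cubes $f_r-v_r=f_r$. Thus every value of $f_r-v_r$ is a convex
combination of values of $f$. Consequently $-b\leq h_r\leq a$ for small
$r$.

On $Z$ we have $f_r-v_r=\bar c$. As $r\to0$, this number tends to the
average of $f$ over $B$. Since $f$ has zero mean, that average is at
most $2\eta\|f\|_\infty$ in absolute value. Therefore
$\limsup_{r\to0}\|h_r\|_1\leq4\eta\|f\|_\infty<\delta$.

Finally, $f_r$ is locally constant near the support of $v_r$. The two
functions therefore Poisson commute, and
$\phi_{h_r}^t=\phi_{f_r}^t\phi_{v_r}^{-t}$. By Lemma~\ref{lem-small},
\[
 d_\infty(\phi_{h_r}^t,\phi_f^t)\leq Cr^2+2t\|f_r-f\|_\infty
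 \longrightarrow0 .
\]
The functions $h_r$, for $r$ small, form the required sequence. \qed

\subsection{Proof of Proposition~\ref{prop-compare}}

We use the following form of the theorems of
Hardy--Littlewood--P\'olya and Birkhoff (see~\cite{MOA}). If
$x,y\in\R^L$ satisfy $\sum x_i=\sum y_i$ and
\begin{equation}\label{eq-HLP}
 \sum_i(x_i-s)_+\leq\sum_i(y_i-s)_+\qquad\text{for all }s\in\R,
\end{equation}
then $x$ is a convex combination of coordinate permutations of $y$. Set
\[
 \delta=\min\Bigl\{\int(g-a)_+\,d\mu,\ \int(-g-b)_+\,d\mu\Bigr\}>0,
\]
and let $h$ and $\|\cdot\|$ be as in the statement.

\medskip
\noindent{\bf Step I (Choosing grids):} By
Theorem~\ref{thm-known}(i) and the Hahn--Banach and Riesz theorems,
there is a finite signed measure $m$ on $M$ such that
\[
 \int h\,dm=\|h\|,\qquad\int f\,dm\leq\|f\|\quad\text{for all }f\in\A .
\]
Let $\varrho=|m|+\mu$. For each $k\geq1$, take a frame from
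Lemma~\ref{lem-frame} with $\eta=1/k$. Then take $r<r_0$ so small that
$g$ and $h$ oscillate by less than $1/k$ on each cell of $B$. The walls
of the cells are $\varrho$-null, so we can finally take $\theta$ so
small that $\varrho(M\setminus\bigcup_{i=1}^LQ_i)<1/k$.

Let $\bar h$ and $\bar g$ be the averages of the numbers $h(z_i)$ and
$g(z_i)$, and put
\[
 x_i=h(z_i)-\bar h,\qquad y_i=g(z_i)-\bar g .
\]
The cells have equal volume, so as $k\to\infty$ we have
$\bar h,\bar g\to0$ and
\[
 \frac1L\sum|x_i|\to\|h\|_1<\delta,\qquad
 \frac1L\sum(y_i-a-|\bar h|)_+\to\int(g-a)_+\,d\mu\geq\delta .
\]

\noindent{\bf Step II (Majorization):} Let $k$ be large. For
$0\leq s\leq a+|\bar h|$, the last two limits give
\[
 \sum(x_i-s)_+\leq\sum|x_i|\leq\sum(y_i-a-|\bar h|)_+
 \leq\sum(y_i-s)_+ .
\]
For larger $s$ the left-hand side vanishes. Thus~\eqref{eq-HLP} holds
for $s\geq0$. The same argument, with $b$ in place of $a$, gives
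$\sum(s-x_i)_+\leq\sum(s-y_i)_+$ for $s\leq0$. Since
$\sum x_i=\sum y_i=0$, this is equivalent to~\eqref{eq-HLP} for
$s\leq0$. Hence $x_i=\sum_\sigma t_\sigma y_{\sigma(i)}$ for some
weights $t_\sigma\geq0$ with $\sum t_\sigma=1$.

Let $\psi_\sigma$ realize $\sigma$, and put
$G=\sum_\sigma t_\sigma\,g\circ\psi_\sigma$. Then $\|G\|\leq\|g\|$. On
each $Q_i$ we have $|G-h|\leq2/k+|\bar g|+|\bar h|$. On the remaining
set, whose $|m|$-measure is less than $1/k$, we have
$|G-h|\leq\|g\|_\infty+\|h\|_\infty$. Therefore
\[
 \|h\|=\int h\,dm=\int G\,dm+o(1)\leq\|g\|+o(1)
 \qquad\text{as }k\to\infty,
\]
and the proposition follows. \qed

\subsection{Technical Lemmata}\label{subsec-technical}

\begin{proof}[\bf Proof of Lemma~\ref{lem-frame}]
Partition $M$ into finitely many Borel sets, each contained in a
Darboux chart. By inner regularity they contain compact sets $K_j$ with
$\varrho(M\setminus\bigcup K_j)<\eta$. Shrink the charts to pairwise
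disjoint neighbourhoods of the $K_j$. Only countably many level sets of
a coordinate function have positive measure, so after translating the
coordinates all dyadic hyperplanes are null. Finitely many disjoint
open dyadic cubes in these charts cover $\bigcup K_j$ up to a null set.
Take them as the $W_\alpha$, and take the $B_\alpha\subset W_\alpha$
sufficiently large.
\end{proof}

The other two lemmas rely on the exchange of neighbouring cells.

\begin{lemma}\label{lem-swap}
Suppose that two cells of a chart $W_\alpha$ share a face. Their
transposition is realized by the time-one map of a function supported
in the interior of the box formed by the two cells. The uniform norm of
this function is at most $C_\theta r^2$, where $C_\theta$ depends only
on $\theta$ and $n$.
\end{lemma}

\begin{proof}[\bf Proof of Lemma~\ref{lem-swap}]
Conjugating by the dilation with factor $r$ replaces a Hamiltonian
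$G(x)$ with $r^2G(x/r)$, so we may assume that $r=1$. The box is then
$\Pi\times(0,1)^{2n-2}$, where $\Pi$ is an open $2\times1$ rectangle in
a symplectic coordinate plane. Place the origin of that plane at the
centre of $\Pi$.

Choose a smooth, convex, centrally symmetric closed disc $D\subset\Pi$
whose interior contains the projections of the two cubes $Q_i$. Foliate
$D\setminus\{0\}$ by centrally symmetric star-shaped curves, which are
round near $0$ and include $\partial D$. Let $I(z)$ be the area
enclosed by the curve through $z$. The flow of $I$ has minimal period
$1$ on each curve. The map $z\mapsto-z$ commutes with this flow and is
a non-trivial involution of each curve, so it is the time-$1/2$ map.
Cutting off $I/2$ near $\partial D$, we obtain
$G_0\in C_c^\infty(\Pi)$ whose time-one map is $z\mapsto-z$ on the two
projections.

Now take $G(z,w)=G_0(z)\zeta(w)$, where
$\zeta\in C_c^\infty((0,1)^{2n-2})$ equals $1$ near
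$[\theta,1-\theta]^{2n-2}$. On the two cubes $\phi_G(z,w)=(-z,w)$. This
map exchanges the cubes and, by the symmetry of $\chi_0$, their bump
functions.
\end{proof}

\begin{proof}[\bf Proof of Lemma~\ref{lem-permute}]
Transpositions of neighbours generate all permutations of the cells of
$W_\alpha$. By Lemma~\ref{lem-swap}, these permutations are realized by
maps supported in $W_\alpha$. It remains to transpose a cell $i$ of
$B_\alpha$ with a cell $j$ of $B_\beta$, where $\alpha\neq\beta$.

The set $U=M\setminus B$ is connected, because $M$ and all the shells
$W_\alpha\setminus B_\alpha$ are connected. Choose a point $p_\alpha$
with dyadic coordinates in each shell. There is a Hamiltonian
diffeomorphism $\psi_{\alpha\beta}$, supported in $U$, that exchanges
$p_\alpha$ and $p_\beta$. We may assume that near both points it is a
translation in the given coordinates. Indeed, a symplectic germ
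$\gamma$ fixing the origin is joined to its linear part by the germs
$s^{-1}\gamma(sx)$, and then to the identity in $\mathrm{Sp}(2n)$.
Cutting off the Hamiltonian of this path shows that $\gamma$ is the
germ of a Hamiltonian diffeomorphism with arbitrarily small support,
which we use to correct $\psi_{\alpha\beta}$.

For all $r$ below a threshold depending only on these finitely many
choices, $\psi_{\alpha\beta}$ exchanges the cells
$i'=p_\alpha+(0,r)^{2n}$ and $j'=p_\beta+(0,r)^{2n}$ by translations,
and these cells lie outside $B$. Let $\tau$ realize the permutation
$(i\,i')(j\,j')$ of the cells of all the charts. Since
$\psi_{\alpha\beta}$ is the identity on $B$, the map
$\tau^{-1}\psi_{\alpha\beta}\tau$ realizes the transposition $(i\,j)$
of $\{1,\dots,L\}$.
\end{proof}

\begin{proof}[\bf Proof of Lemma~\ref{lem-small}]
For small $r$, each $B_\alpha$ has an even number of cells along every
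edge. Split the cells of $B$ into pairs of neighbours, and add up the
corresponding functions from Lemma~\ref{lem-swap}. Their supports are
disjoint. The time-one map $\psi_0$ of the sum therefore realizes an
involution of $\{1,\dots,L\}$ without fixed points. After subtracting
the mean value, we get $d_\infty(\Id,\psi_0)\leq2C_\theta r^2$.

All involutions without fixed points are conjugate in the symmetric
group. By Lemma~\ref{lem-permute}, the involutions
\[
 (1\,2)(3\,4)\cdots(L-1\ \,L)\qquad\text{and}\qquad
 (2\,3)(4\,5)\cdots(L\ 1)
\]
are thus realized by conjugates $\psi_1$ and $\psi_2$ of $\psi_0$. Put
$s_i=a_1+\dots+a_i$, so that $s_L=0$, and let
$v_1=\sum_{i\text{ odd}}s_i\chi_i$ and
$v_2=\sum_{i\text{ even}}s_i\chi_i$. Then
\[
 v=\sum_{i=1}^{L-1}s_i(\chi_i-\chi_{i+1})
 =(v_1-v_1\circ\psi_1^{-1})+(v_2-v_2\circ\psi_2^{-1}).
\]
Linear combinations of the $\chi_i$ Poisson commute, and hence
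\[
 \phi_v=\bigl(\phi_{v_1}\psi_1\phi_{v_1}^{-1}\bigr)\,\psi_1^{-1}\,
 \bigl(\phi_{v_2}\psi_2\phi_{v_2}^{-1}\bigr)\,\psi_2^{-1}.
\]
This is a product of four conjugates of $\psi_0^{\pm1}$, so
$d_\infty(\Id,\phi_v)\leq8C_\theta r^2$.
\end{proof}

\section{Proof of Theorem~\ref{thm-length}}\label{sec-length}

Uniqueness of $N$ follows by considering autonomous flows, and the
final inequalities follow from the length formula. By
Theorem~\ref{thm-inf}, it is therefore enough to show that
\[
 \length_d\{\phi_H^t\}=\int_0^1\|H_t\|_d\,dt .
\]
The inequality $\leq$ follows by applying~\eqref{eq-upper} on each
interval of a partition. For the converse, put
$\Delta_j=\phi_H^{(j+1)/k}(\phi_H^{j/k})^{-1}$. For a fixed
$t\in[j/k,(j+1)/k]$, compare $\Delta_j$ with the autonomous flow of the
function $H_t$:
\[
 d(\Delta_j,\phi_{H_t}^{1/k})
 \leq C\int_{j/k}^{(j+1)/k}\|H_s-H_t\|_\infty\,ds\leq\frac{C'}{k^2},
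\]
where $C'$ does not depend on $j$, $k$ or $t$. Averaging over $t$ and
summing over $j$ gives
\[
 \length_d\{\phi_H^t\}\geq\sum_{j=0}^{k-1}\nu(\Delta_j)
 \geq\int_0^1k\,\nu(\phi_{H_t}^{1/k})\,dt-\frac{C'}k .
\]
By Proposition~\ref{prop-speed} the integrand converges to $\|H_t\|_d$.
Fatou's lemma finishes the proof. \qed

\section{Proof of Theorem~\ref{thm-main}}\label{sec-main}

Fix an $\omega$-compatible almost complex structure $J$ on $M$. By
Gromov compactness, there is a number $\hbar>0$ such that every
non-constant $J$-holomorphic sphere has area at least $\hbar$. The
lower bound we need is the following.

\begin{proposition}\label{prop-onesided}
Let $f$ be a peak function of type $(a,b)$, and let $\tau>0$ be
sufficiently small. If $\phi_H=\phi_f^\tau$ and
$E^+(H)+E^-(H)<\hbar/2$, then $E^+(H)\geq\tau a$ and
$E^-(H)\geq\tau b$.
\end{proposition}

We postpone its proof to Subsection~\ref{subsec-onesided}. Note that by
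convexity, symmetry and monotonicity, every $N\in\NN$ satisfies
\begin{equation}\label{eq-planar}
 \tfrac12N(1,1)(a+b)\leq N(a,b)\leq N(1,1)\max(a,b)
 \qquad\text{for }a,b\geq0 .
\end{equation}

\begin{proof}[\bf Proof of Theorem~\ref{thm-main}]
{\bf Part (i):} Let $d$ be generated by $\|\cdot\|$. By
Theorem~\ref{thm-known}(i), the function $t\mapsto\|H_t\|$ is
continuous for every $H$. The definitions give
\[
 d(\Id,\phi_H)\leq\length_d\{\phi_H^t\}\leq\int_0^1\|H_t\|\,dt<\infty .
\]
Thus $d$ is admissible, and by Theorem~\ref{thm-length} the middle term
equals $\int_0^1\|H_t\|_N\,dt$. Taking the infimum over all $H$ with a
given time-one map, we get $d\leq d_N\leq d$. Taking $H$ autonomous, we
also get
\begin{equation}\label{eq-below}
 \|\cdot\|_N\leq\|\cdot\| .
\end{equation}

\noindent{\bf Part (ii):} Let $f$ be a peak function of type $(a,b)$.
It suffices to show that for all small $\tau>0$ and all $N\in\NN$,
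\begin{equation}\label{eq-recover}
 d_N(\Id,\phi_f^\tau)=\tau N(a,b).
\end{equation}
The inequality $\leq$ is clear. Suppose that $\phi_H=\phi_f^\tau$. By
convexity,
\[
 \int_0^1\|H_t\|_N\,dt\geq N\bigl(E^+(H),E^-(H)\bigr).
\]
If $E^+(H)+E^-(H)<\hbar/2$, the right-hand side is at least
$\tau N(a,b)$ by Proposition~\ref{prop-onesided}. Otherwise,
by~\eqref{eq-planar}, it is at least $N(1,1)\hbar/4$. This is again at
least $\tau N(a,b)$ once $\tau\max(a,b)\leq\hbar/4$.

\medskip
\noindent{\bf Part (iii):} Denote the infimum in the statement by
$N_0(a,b)$. It is homogeneous and symmetric, and $N\leq N_0$
by~\eqref{eq-below}. Let $h_k$ be peak functions of type $(a,b)$ with
$\|h_k\|_1\to0$. Suppose that $g\in\A$ has $\max g\geq a$ and
$\min g\leq-b$. Proposition~\ref{prop-compare}, applied to $cg$ with
$c\downarrow1$, gives $\limsup\|h_k\|\leq\|g\|$. It follows that $N_0$
is non-decreasing in each variable, and that $\|h_k\|\to N_0(a,b)$.
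Adding two such sequences shows that $N_0$ is subadditive.

By Remark~\ref{rmk-extension} we may regard $N_0$ as an element of
$\NN$. By its definition $\|\cdot\|_{N_0}\leq\|\cdot\|$, and so
$d_{N_0}\leq d=d_N$. Part (ii) gives $N_0\leq N$.
\end{proof}

\begin{proof}[\bf Proof of Corollary~\ref{cor-two}]
Write $d=d_N$ and apply~\eqref{eq-planar} with $c=N(1,1)$.
By~\eqref{eq-recover}, the quotient $d_\osc/d_\infty$ takes all the
values $(a+b)/\max(a,b)$, which fill the interval $(1,2]$. Hence the
ratio $2$ cannot be lowered for $d=d_\osc$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop-onesided}}
\label{subsec-onesided}

We first recall the fibration associated with a loop
(cf.~\cite{LM2,M2,P}). Let $\lambda=\{\lambda_t\}_{t\in\R/\Z}$ be a
smooth loop in $\Ham(M,\omega)$ with $\lambda_0=\Id$, generated by
$K_t\in\A$. Let $\xi:\R/\Z\to\R$ be a smooth function such that
\[
 \Theta(x,t):=\xi(t)+K_t(\lambda_tx)>0\qquad\text{for all }x,t .
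\]
Consider the region $\{0\leq s\leq\Theta(x,t)\}$ in
$M\times\R\times\R/\Z$ with the form $\omega+ds\wedge dt$. The
pull-back of $\omega$ under $(x,t)\mapsto\lambda_tx$ is
$\omega+d(K_t\circ\lambda_t)\wedge dt$. Hence the maps sending
$(x,s,t)$ to
\begin{equation}\label{eq-charts}
 \bigl(x,\sqrt{s/\pi}\;e^{2\pi it}\bigr)\qquad\text{and}\qquad
 \bigl(\lambda_tx,\sqrt{(\Theta-s)/\pi}\;e^{-2\pi it}\bigr)
\end{equation}
embed the interior of the region symplectically in $M\times\mathbb C$.
Use them as charts near $\{s=0\}$ and $\{s=\Theta\}$, respectively.
This collapses each boundary component to a copy of $M$, and produces a
closed symplectic manifold $(P,\Omega)=P(\lambda,\xi)$.

Choose a smooth function $\rho$ on the region with $\partial_s\rho>0$,
which equals $s$ near the bottom and $1-(\Theta-s)$ near the top. Then
$(\rho,t)$ defines a fibration $P\to S^2$ with symplectic fibres
$(M,\omega)$ and clutching loop $\lambda$. Let $\iota:M\to P$ be the
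inclusion of the fibre $\{s=0\}$, and let $F\in H^2(P;\R)$ be its
Poincar\'e dual. Put
\[
 \mathrm{area}(P)=\int_0^1\xi\,dt,\qquad
 u=[\Omega]-\mathrm{area}(P)\,F .
\]
Since $K_t$ has zero mean,
$\int_P\Omega^{n+1}=(n+1)\,\mathrm{area}(P)\int_M\omega^n$. As $F^2=0$,
we obtain
\begin{equation}\label{eq-coupling}
 \iota^*u=[\omega],\qquad u^{n+1}=0 .
\end{equation}
These two relations characterize $u$, which is called the coupling
class.

\begin{theorem}\label{thm-nonsqueezing}
If $E^+(K)+E^-(K)<\hbar$, then every symplectically embedded ball of
dimension $2n+2$ in $P(\lambda,\xi)$ has capacity at most
$\mathrm{area}(P)$.
\end{theorem}

Assuming this theorem, we prove the proposition. Take $\tau$ so small
that $c:=\tau(a+b)<\hbar/2$, and that each of the sets $\{f=a\}$ and
$\{f=-b\}$ contains a Darboux ball of capacity $c$. Reparametrizing
time does not change $E^\pm(H)$, so we may assume that $H$ vanishes
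near $t=0,1$ and extend it periodically. Then
$\lambda_t=\phi_H^t\phi_f^{-\tau t}$ is a smooth loop, and its
Hamiltonian satisfies
\[
 K_t(\lambda_tx)=H_t(\lambda_tx)-\tau f(x).
\]
In particular $E^+(K)+E^-(K)<\hbar$.

Let $\zeta$ be any smooth periodic function with $\zeta(t)>-\min H_t$,
and take $\xi=\zeta+\tau a$. Then $\Theta(x,t)>\tau(a-f(x))\geq0$, and
$\Theta>c$ over the set $\{f=-b\}$. By the first chart
in~\eqref{eq-charts}, $P(\lambda,\xi)$ contains the product of a
$2n$-ball of capacity $c$ and a disc of area $c$. It therefore contains
a $(2n+2)$-ball of capacity $c$, and Theorem~\ref{thm-nonsqueezing}
gives
\[
 \tau(a+b)\leq\int_0^1\zeta\,dt+\tau a .
\]
Taking the infimum over $\zeta$, we get $\tau b\leq E^-(H)$. The same
argument for $-f$ and the Hamiltonian $-H_{1-t}$, which generates
$\phi_H^{-1}$, gives $\tau a\leq E^+(H)$. \qed

\subsection{Proof of Theorem~\ref{thm-nonsqueezing}}

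Write $E^\pm=E^\pm(K)$ and $\epsilon=\hbar-E^+-E^->0$. Let $\Lambda$ be
the field of series $\sum c_jq^{t_j}$, where $c_j,t_j\in\R$ and
$t_j\to+\infty$. Define $\partial:\Lambda\to\Lambda$ termwise by
$\partial q^t=tq^t$. We work with even-degree cohomology with
coefficients in $\Lambda$. Using bases of real cohomology, we let
$\partial$ act on the entries of vectors and matrices. We write
$O(q^c)$ for a vector or matrix in which all exponents are at least
$c$. This condition is preserved by $\partial$. Juxtaposition of
classes denotes the cup product, and we write $\omega$ for $[\omega]$.

\medskip
\noindent{\bf Step I (Facts from Gromov--Witten theory):} We use the
genus zero Gromov--Witten invariants $\langle\,\cdots\rangle_A$ of
closed symplectic manifolds~\cite{FO,LT}. They are invariant under
deformation of the symplectic form, satisfy the divisor and unit
axioms, and define an associative quantum product $*$, which is
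commutative in even degrees. If an invariant is non-zero, then for
every compatible almost complex structure there is a stable holomorphic
curve in the class $A$ that meets given submanifolds dual to the
insertions.

On $M$ we weight a class $\beta$ by $q^{\omega(\beta)}$. By the choice
of $\hbar$, the quantum product of two real classes on $M$ differs from
their cup product by $O(q^\hbar)$.

On $P$ there is an $\Omega$-compatible almost complex structure for
which the projection to $S^2$ is holomorphic, and which equals $J$ on
$\iota(M)$. It is obtained from the splitting of $TP$ into the vertical
bundle and its $\Omega$-orthogonal complement. Hence a class $A\neq0$
with a non-zero invariant has $F(A)\geq0$, and moreover:
\begin{enumerate}
\item[(a)] If $F(A)=0$, then $u(A)=\Omega(A)>0$. If in addition
$\langle x,\iota_*y\rangle_A\neq0$ for some $x,y$, then
$u(A)\geq\hbar$. Indeed, a connected curve of degree zero over $S^2$
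that meets $\iota(M)$ is contained in it.
\item[(b)] If $F(A)=1$, then $u(A)\geq-E^-$. Indeed, the allowed
functions $\xi$ form a convex set, so the manifolds $P(\lambda,\xi)$
are deformations of one another, with the same classes $u$ and $F$.
Thus $u(A)+\int\xi\,dt>0$ for all allowed $\xi$, and the infimum of
$\int\xi\,dt$ is $E^-$.
\end{enumerate}
Define $\Lambda$-linear operators $T$ and $R$ on the cohomology of $P$
by
\begin{align*}
 \int_P(Tx)\,y&=\int_Puxy+\sum_{F(A)=0,\ A\neq0}
 u(A)\,\langle x,y\rangle_A\,q^{u(A)},\\
 \int_P(Rx)\,y&=\sum_{F(A)=1}\langle x,y\rangle_A\,q^{u(A)} .
\end{align*}
By (a), $T$ differs from multiplication by $u$ only in terms with
positive exponents. By (a), (b) and the unit axiom,
\begin{equation}\label{eq-TR}
 \iota^*T=\omega\,\iota^*+O(q^\hbar),\qquad R=O(q^{-E^-}),\qquad
 R(1)=0 .
\end{equation}

We also use Seidel's theorem (\cite{Se,LMP}; see~\cite{M1} for general
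$M$). It states that the operator $\Psi=\iota^*R\,\iota_*$ is quantum
multiplication on $M$ by the class $S=\Psi(1)$, and that $\bar S*S=1$,
where $\bar S$ is the corresponding class for the loop
$\{\lambda_t^{-1}\}$. That loop is generated by $-K_t\circ\lambda_t$.
Hence $S=O(q^{-E^-})$ and $\bar S=O(q^{-E^+})$, and it follows that
\begin{equation}\label{eq-seidel}
 \Psi=S\cup(\cdot)+O(q^{\hbar-E^-}),\qquad
 \bar SS=1+O(q^\epsilon).
\end{equation}
Let $\sigma,\bar\sigma\in\Lambda$ be the components of $S,\bar S$ in
$H^0(M)$. Then $\bar\sigma\sigma=1+O(q^\epsilon)$, so the leading terms
of $\sigma$ and $\bar\sigma$ are $c_0q^\kappa$ and
$c_0^{-1}q^{-\kappa}$ for some $c_0\neq0$ and $\kappa\in\R$. Our goal
is to prove that $\kappa=0$.

\medskip
\noindent{\bf Step II (Associativity):} In the quantum product of $P$,
weight a class $A$ by $q^{u(A)}z^{F(A)}$, where $z$ is a formal
variable. By Gromov compactness the product is defined over
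$\Lambda[[z]]$. By the divisor axiom, modulo $z^2$,
\[
 u*x=Tx+z\,(\partial R)x,\qquad F*x=Fx+z\,Rx .
\]
Comparing the coefficients of $z$ in $u*(F*x)=F*(u*x)$, we find
\[
 TRx+(\partial R)(Fx)=F\,(\partial R)x+RTx .
\]
Apply $\iota^*$, and recall that $\iota^*F=0$ and
$Fx=\iota_*\iota^*x$. Write $\Sigma=\iota^*R$, and let $\equiv$ denote
equality up to $O(q^{\hbar-E^-})$. By~\eqref{eq-TR}
and~\eqref{eq-seidel},
\[
 \Sigma T=\iota^*TR+(\partial\Psi)\,\iota^*
 \equiv\omega\,\Sigma+(\partial S)\,\iota^* .
\]
The class $T^j(1)$ has no negative exponents, and
$\iota^*T^j(1)=\omega^j+O(q^\hbar)$. Therefore
\[
 \Sigma T^{j+1}(1)\equiv\omega\,\Sigma T^j(1)+(\partial S)\,\omega^j .
\]
Starting from $\Sigma(1)=0$, we obtain by induction
\begin{equation}\label{eq-derivative}
 \Sigma T^{n+1}(1)\equiv(n+1)(\partial S)\,\omega^n .
\end{equation}

\noindent{\bf Step III (The leading exponent vanishes):} Let
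$w=T^{n+1}(1)$. Since $u^{n+1}=0$ by~\eqref{eq-coupling}, all exponents
in $w$ are strictly positive. Since $\omega^{n+1}=0$, we have
$\iota^*w=O(q^\hbar)$. Thus the coefficients of $w$ with exponents
below $\hbar$ lie in $\ker\iota^*$. By the Wang sequence of
$P\to S^2$, this kernel is the image of $\iota_*$. Consequently
\[
 w=\iota_*y+O(q^\hbar),
\]
where $y$ is a class on $M$ all of whose exponents are strictly
positive. Then $\Sigma w\equiv\Psi y\equiv Sy$. Substitute this
in~\eqref{eq-derivative} and multiply by $\bar S$.
Using~\eqref{eq-seidel}, we get
\[
 y=(n+1)\,\bar S\,(\partial S)\,\omega^n+O(q^\epsilon)
  =(n+1)\,\bar\sigma\,(\partial\sigma)\,\omega^n+O(q^\epsilon).
\]
The second equality holds because $\omega^n$ has top degree. The
coefficient of $q^0$ is zero on the left and $(n+1)\kappa\,\omega^n$ on
the right. Hence $\kappa=0$.

\medskip
\noindent{\bf Step IV (Conclusion):} Let $\mathrm{pt}$ be the class
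dual to a point of $P$. By the definition of $S$,
\[
 \sigma=\sum_{F(A)=1}\langle F,\mathrm{pt}\rangle_A\,q^{u(A)} .
\]
Since $\kappa=0$, there is a class $A$ with $F(A)=1$, $u(A)=0$ and
$\langle F,\mathrm{pt}\rangle_A\neq0$. It has
$\Omega(A)=\mathrm{area}(P)$. We finish with Gromov's
argument~\cite{G}. Given an embedded ball of capacity $c$ and a number
$c'<c$, choose a compatible almost complex structure that is standard
on the concentric ball of capacity $c'$. A stable curve in the class
$A$ passes through the centre, and the monotonicity inequality gives
$c'\leq\Omega(A)$. Thus $c\leq\mathrm{area}(P)$. \qed

\section{Appendix}

The following argument adapts the Appendix of~\cite{BO} from norms to
metrics.

\begin{proof}[\bf Proof of Lemma~\ref{lem-continuity}]
The flows $\alpha(t)^{-1}\alpha_k(t)$ converge smoothly to the constant
path. Their normalized Hamiltonians $H^k$ therefore tend to zero in
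$C^\infty([0,1]\times M)$. We must show that $\nu(\phi_{H^k})\to0$. If
this fails, then after passing to a subsequence there is $c>0$ such
that
\[
 \nu(\phi_{H^k})\geq c\qquad\text{and}\qquad
 \|H^k\|_{C^k}\leq2^{-k^2}\qquad\text{for all }k\geq1 .
\]
Let $\beta:[0,1]\to[0,1]$ be smooth, equal to $0$ near $0$ and to $1$
near $1$. For $t$ in the interval $I_k=[1-2^{1-k},1-2^{-k}]$, put
\[
 G_t=2^k\beta'(s)\,H^k_{\beta(s)},\qquad\text{where }s=2^k(t-1)+2,
\]
and set $G_1=0$. For $k\geq j$, the $C^j$-norm of $G$ on $I_k\times M$
is at most $C_j2^{k(j+1)-k^2}$, which tends to zero as $k\to\infty$.
Hence $G$ is smooth on $[0,1]\times M$. The increment of its flow over
$I_k$ is $\phi_{H^k}$. This flow is thus a smooth path of infinite
$d$-length, contradicting admissibility.
\end{proof}

\end{document}
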